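\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bR}{\bar R}
\newcommand{\bc}{\bar c}
\newcommand{\T}{\mathcal T}
\newcommand{\ds}{\frac{\mathrm d}{\mathrm ds}}

\title{Global stability of the self-similar gravity current}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the $t^{2/3}$ spreading law for a finite volume of heavy fluid released in a channel, in the shallow water model with the von K\'arm\'an--Benjamin front condition. For every Froude number $F\in(0,2)$ and all bounded data there is a global entropy solution, and every entropy solution converges to the similarity solution of Fannelop, Waldman and Hoult. The data may be large, and bores and dry regions are allowed. For $F\le\frac95$, which includes the classical values, we obtain the optimal rate $t^{-1/2}$ and show that the first correction to the front position is almost periodic in $\log t$.

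The main difficulty is that no pointwise convergence is available for entropy solutions. We replace it by a space-time $L^6$ estimate, and we construct a convex entropy adapted to the reflection of waves of any amplitude at the front.
\end{abstract}

\section{Introduction and the main result}

The standard model for a heavy fluid spreading along a horizontal channel beneath a deep, lighter one is the shallow water system. Its unknowns are the depth $h\ge0$, the velocity $u$ and the position $X$ of the front. With the reduced gravity set to one, it reads
\begin{equation}\label{E:SW}
h_t+(hu)_x=0,\qquad (hu)_t+\big(hu^2+\tfrac12h^2\big)_x=0,\qquad 0<x<X(t).
\end{equation}
The channel is closed at $x=0$. The ambient fluid acts only through the front condition of von K\'arm\'an~\cite{vK} and Benjamin~\cite{Be}:
\begin{equation}\label{E:BC}
u=0\ \text{ at }x=0,\qquad \dot X=u=F\sqrt h\ \text{ at }x=X(t).
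\end{equation}
Their theory gives the Froude number $F=\sqrt2$, and the experiments of~\cite{HS} give $F\approx1.19$. We prescribe data
\begin{equation}\label{E:DATA}
X_0>0,\qquad h_0,u_0\in L^\infty(0,X_0),\qquad h_0\ge0,\qquad M:=\int_0^{X_0}h_0\dd x>0.
\end{equation}
The basic example is the \emph{lock release} $h_0=1$, $u_0=0$.

In 1972, in their work on oil slicks, Fannelop and Waldman~\cite{FW} and Hoult~\cite{Ho} found the self-similar solution of volume $M$,
\begin{equation}\label{E:SS}
\bar X=\Big(\frac{27F^2M}{12-2F^2}\Big)^{\frac13}t^{\frac23},\qquad \bar u=\frac{2x}{3t},\qquad
\bar h=\frac{x^2+(4F^{-2}-1)\bar X^2}{9t^2}.
\end{equation}
Its depth is positive precisely when $F<2$, which we assume throughout. It is the usual explanation of the $t^{2/3}$ law observed in the laboratory~\cite{HS,RS}. This explanation requires that an arbitrary release approach~\eqref{E:SS}, and that is what we prove.

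\begin{theorem}[Informal statement]
Problem~\eqref{E:SW}--\eqref{E:DATA} has a global entropy solution, and every entropy solution converges to~\eqref{E:SS} at an algebraic rate. If $F\le\frac95$, the relative error is $O(t^{-1/2})$, and this rate is optimal.
\end{theorem}

The precise statement is Theorem~\ref{T:MAIN}. The closest earlier work is that of Grundy and Rottman~\cite{GR}. They showed by normal modes that~\eqref{E:SS} is linearly stable and is approached in an oscillatory way, and they observed the convergence in numerical computations. The exponent and the frequencies in our theorem are those of their linearised problem. Mathunjwa and Hogg~\cite{MH} extended the linear analysis of the circular current to non-symmetric perturbations. Hogg~\cite{Hg} integrated the lock release in the hodograph plane, a method which applies while the flow is free of bores. To our knowledge there was no nonlinear convergence theorem for~\eqref{E:SW}--\eqref{E:BC}, even near~\eqref{E:SS}. Steady fronts of the two-fluid Euler equations are a different subject, for which we refer to~\cite{CWW}.

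System~\eqref{E:SW} is isentropic gas dynamics with adiabatic exponent $2$. Large solutions are obtained by compensated compactness~\cite{Ta,Di,LPS}, which has also been applied to free pistons~\cite{Tk}. They are only known to be bounded and to satisfy the entropy inequalities. Qualitative decay results in this class can be found in~\cite{CF,Tl,Ts}. In the presence of friction there are also algebraic rates of convergence to the Barenblatt profile~\cite{HPW,LX}. In our problem there is no friction, and energy is lost only in bores and at the front.

\subsection{Main ideas of the proof and outline}

In self-similar variables $(s,y)$, with $e^{3s}=1+3t$, the solution~\eqref{E:SS} becomes a steady state. In Section~\ref{S:CONV} we bound any entropy solution by a steady state of larger volume. We then show that the relative energy $E$, in the sense of Dafermos and DiPerna (see~\cite{Da}), decreases to zero.

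The rate $t^{-1/2}$ corresponds to $E\lesssim e^{-3s}$. It cannot be read off from the energy inequality, because part of the decay comes from reflections at the front. As in boundary control~\cite{CAB}, we give different weights to the two families of waves. This creates three difficulties.

\emph{Cubic terms in the interior.} Smallness of $E$ does not make these negligible. In Section~\ref{S:L6} we show that the sixth power of the perturbation has space-time integral $O(E^2)$. We use the interaction identity, a quantitative div-curl lemma which goes back to Varadhan (see~\cite{GP}, and~\cite{HHLX} for a recent use in viscous flow). The key point is that the determinant of two polynomial relative entropy pairs is nonnegative on the whole state space.

\emph{Bores and large waves at the front.} Bores must dissipate the weighted energy, so it has to come from a convex entropy. Moreover, at the optimal rate its flux through the front leaves no quadratic dissipation to absorb errors. In Section~\ref{S:TOP} we generate the entropy by a piecewise linear function with two corners. The first corner produces the weights and gives the flux the right sign whenever the front is too slow. The second takes care of a front that is too fast.

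\emph{Lower order terms.} In Section~\ref{S:LOW} these are removed, with no loss in the exponent, by an explicit nonlocal correction.

Section~\ref{S:PROOF} completes the proof. The construction of solutions is independent of the rest and is given in Appendix~\ref{A:EX}.

\section{Precise formulation of stability}

\subsection{Entropy solutions}

We use the weak entropies of Lions, Perthame and Tadmor~\cite{LPT}. For a \emph{generator} $g=g(\xi)$ let
\[
\chi=\frac1{2\pi}\sqrt{\big(4h-(\xi-u)^2\big)_+},\qquad
\eta_g=\int g\chi\dd\xi,\qquad \psi_g=\int\frac{u+\xi}2\,g\chi\dd\xi.
\]
Smooth solutions satisfy $\pa_t\eta_g+\pa_x\psi_g=0$. The generators $1$, $\xi$ and $\xi^2/2$ give volume, momentum and energy. Put
\[
\omega(p)=\tfrac2\pi\sqrt{(1-p^2)_+},\qquad \varpi(p)=\tfrac43(1-p^2)\omega(p),
\]
so that $\varpi'=-4p\omega$ and $\eta_g=h\int g(u+2\sqrt h\,p)\omega(p)\dd p$. Differentiating twice in the conserved variables $(h,hu)$ and integrating by parts in $p$, we find the Hessian
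\begin{equation}\label{E:HESS}
\nabla^2\eta_g=\int g''(u+2\sqrt h\,p)\big(\mathrm dh^2+2p\sqrt h\,\mathrm dh\,\mathrm du+h\,\mathrm du^2\big)\omega(p)\dd p.
\end{equation}
In particular, $\eta_g$ is convex if $g$ is.

When the front has speed $b\ge0$, condition~\eqref{E:BC} prescribes the state $U_b$ with depth $h_b=b^2/F^2$ and velocity $b$. The entropy flux through the front is then
\begin{equation}\label{E:PSI}
\Psi(g;b):=(\psi_g-b\eta_g)(U_b)=\frac{b^4}{2F^4}\int g'\Big(b+\frac{2b}Fp\Big)\varpi(p)\dd p.
\end{equation}
We do not want to assume that solutions have traces. We therefore describe the front speed by a Young measure, in the spirit of~\cite{Sz}. Call a function $\varphi(t,x,\xi)$ \emph{admissible} if it is locally Lipschitz, convex in $\xi$, and even in $\xi$ at $x=0$.

\begin{definition}\label{D:SOL}
Let $X$ be locally Lipschitz with $X(0)=X_0$. Let $h\ge0$ and $u$ be measurable on $\{0<x<X(t)\}$ and bounded for bounded $t$. We call $(X,h,u)$ an \emph{entropy solution} if there is a measurable family of probability measures $\nu_t$ on $[0,\infty)$, with supports bounded for bounded $t$, such that $\dot X=\av b$ and
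\begin{equation}\label{E:DEF}
\int_0^\infty\!\!\int_0^{X}(\eta_{\varphi_t}+\psi_{\varphi_x})\dd x\dd t+\int_0^{X_0}\eta_{\varphi(0,x,\cdot)}(h_0,u_0)\dd x
\ge\int_0^\infty\av{\Psi(\varphi(t,X,\cdot);b)}\dd t
\end{equation}
for all admissible $\varphi$ that vanish for large $t$. Here $\av\cdot$ is the integral against $\nu_t(\mathrm db)$.
\end{definition}

\begin{remark}[The front condition]
A solution of the entropy inequalities whose strong traces obey~\eqref{E:BC} satisfies~\eqref{E:DEF}, with $\nu_t$ the Dirac mass at $\dot X$. Conversely, suppose that an entropy solution has a strong trace $(h,u)$ at the front. Localising~\eqref{E:DEF} there gives $(\psi_g-\dot X\eta_g)(h,u)\ge\av{\Psi(g;b)}$ for convex $g$. The choices $g=\pm1$, $\pm\xi$, $\xi^2/2$ yield
\[
h(u-\dot X)=0,\qquad F^4h^2=\av{b^4},\qquad \av{b^4}\av b\ge\av{b^5}.
\]
The last inequality forces $\nu_t$ to be a Dirac mass. Hence the front condition in~\eqref{E:BC} holds.
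\end{remark}

\subsection{Precise statement of the main theorem}

Define
\[
c(y)=\sqrt{1+y^2},\qquad \bar m(y)=y+\tfrac13y^3,\qquad \bR=\frac F{\sqrt{4-F^2}},\qquad \bc=c(\bR),
\]
so that $2\bR=F\bc$. Let $k_1<k_2<\cdots$ be the eigenvalues of
\begin{equation}\label{E:SL}
-(c^{-2}f')'=k\,c^{-4}f,\qquad f(0)=f(\bR)=0.
\end{equation}

\begin{theorem}[Main theorem]\label{T:MAIN}
Let $0<F<2$. Set $\kappa=\frac32$ if $F\le\frac95$, and $\kappa=1$ otherwise.
\begin{enumerate}
\item[(a)] \emph{(Existence.)} For all data~\eqref{E:DATA} there is a global entropy solution.
\item[(b)] \emph{(Convergence.)} For every entropy solution there is a constant $C$ such that, for almost every $t\ge1$,
\[
t^{-\frac23}|X-\bar X|+t^{\frac13}\|h-\bar h\|_{L^2(0,X)}+t^{\frac13}\|\sqrt h\,(u-\bar u)\|_{L^2(0,X)}\le Ct^{-\kappa/3}.
\]
Here $\bar h$ and $\bar u$ are given by~\eqref{E:SS} for all $x\ge0$.
\item[(c)] \emph{(Oscillation of the front.)} If $F\le\frac95$, every entropy solution satisfies
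\[
X(t)=\bar X(t)+t^{\frac16}\,\mathfrak p(\log t)+o(t^{\frac16}),
\]
where $\mathfrak p$ is a uniform limit of trigonometric polynomials with frequencies $\pm\frac13\sqrt{k_j-9/4}$.
\item[(d)] \emph{(Optimality.)} For each $F\le\frac95$ there is a smooth solution with $\mathfrak p\not\equiv0$.
\end{enumerate}
\end{theorem}

\begin{remark}
We neither prove nor use uniqueness. The restriction $F\le\frac95$ enters only through the inequality $k_1>\frac94$. For $F>\frac95$ we do not claim that the rate is optimal.
\end{remark}

\subsection{Self-similar formulation}

Fix an entropy solution, and set $u=0$ where $h=0$. After a dilation of $(t,x)$ we may assume that $M=\bar m(\bR)$. Let
\[
e^{3s}=1+3t,\qquad x=e^{2s}y,\qquad X=e^{2s}R,\qquad h=e^{-2s}H,\qquad u=e^{-s}V,
\]
and rescale $\xi$ and $b$ in the same way as $u$, keeping their names. Then $\dot R=\av{b-2R}$. For admissible $\varphi(s,y,\xi)$, inequality~\eqref{E:DEF} becomes
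\begin{equation}\label{E:KIN}
\ds\int_0^R\eta_\varphi\dd y\le\int_0^R\!\!\int\chi\,\T\varphi\dd\xi\dd y-\av{\Psi(\varphi(s,R,\cdot);b)},
\end{equation}
where $\chi$ is evaluated at $(H,V)$ and
\[
\T=\pa_s+\xi\pa_\xi+\big(\tfrac12(V+\xi)-2y\big)\pa_y .
\]
Such inequalities are understood in distributions, and they may be integrated from $s=0$. The solution~\eqref{E:SS}, shifted in time by $\frac13$, is the steady state $H=c^2$, $V=2y$, $R=\bR$. We write
\begin{gather*}
n=H-c^2,\qquad v=V-2y,\qquad q=Hv,\qquad \delta=(n,q),\qquad r=R-\bR,\\
P=\tfrac12(H^2-c^4),\qquad Q=Hv^2+\tfrac12n^2 .
\end{gather*}
Note that $Hv^2+P=c^2n+Q$. A subscript $b$ means evaluation at $y=R$ in the state $U_b$. For instance, $v_b=b-2R$.

Let $\beta(s,y)$ be Lipschitz. Taking $\varphi=\pm\beta$ and $\varphi=\pm\beta(\xi-2y)$ in~\eqref{E:KIN} gives
\begin{align}
\ds\int_0^Rn\beta&=\int_0^R(n\beta_s+q\beta_y)-c(R)^2\dot R\,\beta(R),\label{E:MASS}\\
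\ds\int_0^Rq\beta&=\int_0^R\big(q\beta_s-q\beta+(c^2n+Q)\beta_y+2yn\beta\big)-\av{P_b}\beta(R).\label{E:MOM}
\end{align}
In~\eqref{E:MOM} we require $\beta(s,0)=0$. In the interior these identities say that
\begin{equation}\label{E:PERT}
n_s+q_y=0,\qquad q_s+q+c^2n_y+Q_y=0.
\end{equation}

\subsection{Relative entropies}

For a generator $g(y,\xi)$ consider the three integrals
\[
\int g\chi\dd\xi,\qquad \int\big(\tfrac12(V+\xi)-2y\big)g\chi\dd\xi,\qquad \int\chi\,\T g\dd\xi.
\]
Let $\bar\eta,\bar\psi,\bar\Sigma$ be their values at the steady state. Subtracting these values, we obtain functions $\eta,\psi,\Sigma$ of $(y,\delta)$, which we call the \emph{relative triple} of $g$. Since the steady state is a smooth solution, $\bar\psi'=\bar\Sigma$. Hence $\eta_s+\psi_y=\Sigma$ along every smooth solution. For admissible $g$ we have $\bar\psi(0)=0$, and~\eqref{E:KIN} gives
\begin{equation}\label{E:REL}
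\ds\int_0^R\eta\le\int_0^R\Sigma-\av{\Phi(R,b)},
\end{equation}
where
\begin{equation}\label{E:PHI}
\Phi(R,b)=(\psi-v\eta)_b=\Psi(g(R,\cdot);b)-\bar\psi(R)+(b-2R)\bar\eta(R).
\end{equation}
We call $g$ \emph{tangent} if its relative triple is smooth near $\delta=0$ and $\nabla_\delta\eta(y,0)=0$.

\begin{lemma}\label{L:TAN}
If $g$ is tangent, then $\eta,\psi,\Sigma=O(|\delta|^2)$ for bounded $y,H,V$. Their quadratic Taylor polynomials at $\delta=0$ satisfy
\[
\pa_n\psi^{(2)}=c^2\pa_q\eta^{(2)},\qquad \pa_q\psi^{(2)}=\pa_n\eta^{(2)},\qquad \Sigma^{(2)}=\pa_y\psi^{(2)}-q\,\pa_q\eta^{(2)},
\]
where $\pa_y$ is taken at fixed $\delta$.
\end{lemma}

\begin{proof}
Write~\eqref{E:PERT} as $\delta_s+\mathcal A(y,\delta)\delta_y+S(y,\delta)=0$. Here $\mathcal A(y,0)=\left(\begin{smallmatrix}0&1\\c^2&0\end{smallmatrix}\right)$ and $S=(0,q)+O(|\delta|^2)$. The identity $\eta_s+\psi_y=\Sigma$ for all smooth solutions means that $\nabla_\delta\psi=\nabla_\delta\eta\,\mathcal A$ and $\Sigma=\pa_y\psi-\nabla_\delta\eta\cdot S$. Expand these two relations at $\delta=0$.
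\end{proof}

The generators $g_1=\frac12(\xi-2y)^2-c^2$ and $g_2=\frac13(\xi-2y)^3-c^2(\xi-2y)$ are tangent. Using $\int(\xi-V)^2\chi=H^2$ and $\int(\xi-V)^4\chi=2H^3$, we compute their relative pairs:
\begin{equation}\label{E:PAIRS}
\begin{aligned}
\eta_1&=\tfrac12Hv^2+\tfrac12n^2,&\psi_1&=\tfrac12Hv^3+Hnv,\\
\eta_2&=\tfrac13Hv^3+Hnv,\qquad&\psi_2&=\tfrac13Hv^4+H(\tfrac32H-c^2)v^2+\tfrac16(2H+c^2)n^2 .
\end{aligned}
\end{equation}
Smooth solutions satisfy $v_s+vv_y+v+n_y=0$, from which $\Sigma_1=-Hv^2$.

\section{Pointwise bounds and convergence}\label{S:CONV}

\begin{proposition}\label{P:BOUND}
The quantities $H$, $V$, $R$, $1/R$ and the support of the law of $b$ are bounded uniformly in $s\ge0$.
\end{proposition}

\begin{proof}
Let $w=V+2\sqrt H$ and $z=V-2\sqrt H$, so that $2\pi\chi=\sqrt{((w-\xi)(\xi-z))_+}$. For $a>0$ set
\[
c_a=\sqrt{y^2+a^2},\qquad W=2y+2c_a,\qquad Z=2y-2c_a .
\]
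Then $c_aW'=W>0$ and $c_aZ'=-Z>0$. It follows that
\begin{align}
\T(\xi-W)_+&=\mathbf 1_{\xi>W}\Big[\xi-W-\tfrac14W'\big(2(\xi-W)+(w-W)+(z-Z)\big)\Big],\label{E:TW}\\
\T(Z-\xi)_+&=\mathbf 1_{\xi<Z}\Big[Z-\xi+\tfrac14Z'\big(2(\xi-Z)+(w-W)+(z-Z)\big)\Big].\notag
\end{align}
The function $\varphi=(\xi-W)_++(Z-\xi)_+$ is admissible. Choose $a$ so large that $R<a\bR$ and $\eta_\varphi=0$ at $s=0$. We work on the maximal time interval on which $R<a\bR$.

Since $z\le\xi\le w$ on the support of $\chi$, the two identities give
\[
\int\chi\,\T\varphi\dd\xi\le\eta_\varphi+C(w-W)_+^{3/2}(Z-z)_++C(Z-z)_+^{3/2}(w-W)_+
\]
on bounded time intervals. The last two terms vanish unless $z<Z$ and $w>W$. In that case $\eta_\varphi\gtrsim(w-W)^{5/2}+(Z-z)^{5/2}$, because $W-Z\ge4a$. Hence $\int\chi\,\T\varphi\le C\eta_\varphi$.

By~\eqref{E:PSI}, $\Psi(\varphi;b)$ is a nonnegative multiple of $\mathbb P(\xi>W)-\mathbb P(\xi<Z)$, for a law which is symmetric about $b$ and has support $[b-2b/F,b+2b/F]$. The condition $R<a\bR$ is equivalent to $2R<Fc_a(R)$. If $b\le2R$, the support therefore lies in $[Z(R),W(R)]$ and $\Psi=0$. If $b>2R=\frac12(W+Z)(R)$, symmetry gives $\Psi\ge0$, with strict inequality when $(1+2/F)b>W(R)$.

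Gr\"onwall's inequality applied to~\eqref{E:KIN} now shows that $\eta_\varphi=0$ and $\av\Psi=0$ almost everywhere. Thus $Z\le z\le w\le W$ where $H>0$, and $(1+2/F)b\le W(R)$ almost surely. In particular,
\[
\dot R\le\frac{W(R)}{1+2/F}-2R.
\]
The right-hand side is smooth and vanishes at $R=a\bR$, so this value is never reached. Finally, $M\le R\sup H$ bounds $R$ from below.
\end{proof}

From now on constants may depend on $F$ and on these bounds. Define
\[
E=\int_0^R\eta_1\dd y+\Gamma(R),\qquad \Gamma(R)=\frac12\int_{\bR}^R\Big(\frac{16y^4}{F^4}-c^4\Big)\dd y,\qquad D=\av{v_b^2}.
\]
Since $4y^2/F^2-c^2=(y^2-\bR^2)/\bR^2$, we have $\Gamma\simeq r^2$. We also have $\eta_1\simeq Q\simeq|\delta|^2$. This is clear when $H\ge\frac12$, and when $H<\frac12$ all three are comparable to $1$. Therefore
\begin{equation}\label{E:EQUIV}
E\simeq\int_0^R|\delta|^2\dd y+r^2 .
\end{equation}
For the generator $g_1$,
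\[
\Phi=v_bP_b=v_b\Gamma'(R)+\frac{v_b\big(b^4-(2R)^4\big)}{2F^4}.
\]
Hence~\eqref{E:REL} gives, for some $c_0>0$,
\begin{equation}\label{E:ENERGY}
\dot E\le-\int_0^RHv^2\dd y-c_0D.
\end{equation}
We identify $E$ with its nonincreasing representative.

\begin{proposition}\label{P:CONV}
$E(s)\to0$ as $s\to\infty$.
\end{proposition}

\begin{proof}
Let $H_j(s,y)=H(s+j,y)$ for $0<s<1$, extended by zero beyond the front, and define $q_j,R_j$ likewise. By~\eqref{E:ENERGY}, $\int_j^{j+1}(\int Hv^2+D)\to0$. Along a subsequence, $R_j$ therefore tends uniformly to a constant $R_\infty>0$. The primitives $M_j=\int_0^yH_j$ are uniformly Lipschitz, and $\pa_sM_j=-q_j\to0$ in $L^2$. We may thus assume that $M_j\to M_\infty(y)$ uniformly and that $H_j\rightharpoonup H_\infty:=M_\infty'$.

Take $\beta=\zeta(s)(M_j-M_\infty)$ in~\eqref{E:MOM}, with $0\le\zeta\in C_c^\infty(0,1)$. This gives $\iint\zeta H_j^2(H_j-H_\infty)\to0$, since all the other terms tend to zero. Consequently
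\[
\iint\zeta|H_j-H_\infty|^3\le\iint\zeta(H_j^2-H_\infty^2)(H_j-H_\infty)\to0.
\]
We can now pass to the limit in~\eqref{E:MOM} with $\beta$ fixed, and obtain
\[
(\tfrac12H_\infty^2)'=2yH_\infty\ \text{ on }(0,R_\infty),\qquad H_\infty(R_\infty)=4R_\infty^2/F^2 .
\]
Integrating from the right end gives $H_\infty=y^2+(R_\infty/\bR)^2$, as this function never vanishes. Its volume is $(R_\infty/\bR)^3M$, so $R_\infty=\bR$ and $H_\infty=c^2$. Thus $\int_j^{j+1}E\to0$ along the subsequence, and monotonicity finishes the proof.
\end{proof}

\section{A space-time estimate}\label{S:L6}

\begin{lemma}\label{L:DET}
For bounded $y,H,V$ we have $\mathfrak D:=\eta_1\psi_2-\eta_2\psi_1\gtrsim|\delta|^6$.
\end{lemma}

\begin{proof}
By homogeneity we may take $c=1$, so that $n=H-1$. From~\eqref{E:PAIRS},
\[
12\mathfrak D=(2H+1)n^4-H(H+5)n^2v^2+H(H^2+2)v^4 .
\]
Because $4(2H+1)(H^2+2)-H(H+5)^2=(H-1)^2(7H+8)$, completing the square gives
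\[
12\mathfrak D=(2H+1)\Big(n^2-\frac{H+5}{2(2H+1)}Hv^2\Big)^2+\frac{7H+8}{4(2H+1)}Hn^2v^4 .
\]
If one of $n^2$ and $Hv^2$ is less than a sufficiently small multiple of the other, the first term is $\gtrsim\eta_1^2\gtrsim\eta_1^3$. Otherwise both are comparable to $\eta_1$, and the second term is $\gtrsim n^2(Hv^2)^2\gtrsim\eta_1^3$.
\end{proof}

\begin{proposition}\label{P:L6}
For every integer $j\ge1$,
\[
\int_j^{j+1}\!\!\int_0^R|\delta|^6\dd y\dd s\lesssim E(j-1)^2.
\]
\end{proposition}

\begin{proof}
Extend $H$ evenly and $V$ oddly to $|y|<R$, and extend all relative pairs by zero to $|y|>R$. Apply~\eqref{E:KIN} to $\varphi(s,y,\xi)+\varphi(s,-y,-\xi)$. This shows that the extended solution satisfies the entropy inequality, with one boundary term at each front, for every $\varphi$ convex in $\xi$. We have $|\delta_b|\lesssim|v_b|+|r|$. By Lemma~\ref{L:TAN}, the relative pair of a convex tangent generator therefore satisfies
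\[
\eta_s+\psi_y\le C|\delta|^2\mathbf 1_{|y|<R}+C(D+r^2)\,\mathfrak m
\]
in distributions, where $\mathfrak m$ is the measure $\mathrm ds$ on the curves $y=\pm R(s)$.

Let $0\le\zeta\in C_c^\infty(j-1,j+2)$ be a translate of a fixed function, equal to $1$ on $[j,j+1]$. By~\eqref{E:EQUIV} and~\eqref{E:ENERGY}, the distribution $(\zeta\eta)_s+(\zeta\psi)_y$ is bounded above by a positive measure of mass $CE(j-1)$. It has compact support and integral zero. Hence it is a measure of total variation at most $2CE(j-1)$.

This applies to $g_1$. It also applies to $Kg_1+g_2$ for large $K$, which is convex on the bounded range of $\xi$ that occurs. So both $\mu_i=(\zeta\eta_i)_s+(\zeta\psi_i)_y$, $i=1,2$, have total variation $\|\mu_i\|\lesssim E(j-1)$.

For smooth compactly supported fields with $\pa_sa_i+\pa_yf_i=\mu_i$, integrating $\pa_s\big(a_2\int_{-\infty}^ya_1\big)$ over the plane gives the interaction identity
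\[
\iint(a_1f_2-a_2f_1)=-\iint\Big(a_2\int_{-\infty}^y\mu_1+\mu_2\int_{-\infty}^ya_1\Big).
\]
We apply it to mollifications of the bounded fields $(\zeta\eta_i,\zeta\psi_i)$ and pass to the limit:
\[
\iint\zeta^2\mathfrak D\le\|\mu_1\|\,\|\zeta\eta_2\|_{L^\infty_sL^1_y}+\|\mu_2\|\,\|\zeta\eta_1\|_{L^\infty_sL^1_y}\lesssim E(j-1)^2 .
\]
Lemma~\ref{L:DET} concludes the proof.
\end{proof}

All nonlinear errors below are bounded by
\[
\vartheta(s)=\int_0^R|\delta|^{5/2}\dd y+E^{1/2}(E+D).
\]
H\"older's inequality gives $\iint|\delta|^{5/2}\le(\iint|\delta|^2)^{7/8}(\iint|\delta|^6)^{1/8}$. With Proposition~\ref{P:L6} and~\eqref{E:ENERGY}, this yields
\begin{equation}\label{E:THETA}
\int_j^{j+1}\vartheta\dd s\lesssim E(j-1)^{9/8}.
\end{equation}

\section{An entropy adapted to the front}\label{S:TOP}

We introduce the unknowns
\begin{equation}\label{E:NG}
N=c^2n-yq,\quad G=q-yn,\qquad\text{so that}\qquad n=N+yG,\quad q=c^2G+yN.
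\end{equation}
Up to weights, they are the linearisations of the product of the Riemann invariants and of the local Froude number. Let
\[
\varrho=b-2\bR=v_b+2r .
\]
From $H_b=\bc^2(b/2\bR)^2$ we obtain $n_b=\bc^2\varrho/\bR-2\bR r$ and $q_b=\bc^2(\varrho-2r)$, up to errors $O(r^2+\varrho^2)$. Therefore
\begin{equation}\label{E:BDRY}
N_b=\frac{\bc^2}{\bR}\varrho+O(r^2+\varrho^2),\qquad G_b=-2r+O(r^2+\varrho^2).
\end{equation}
Note that $\av{r^2+\varrho^2}\lesssim E+D$.

\begin{proposition}\label{P:TOP}
There is an admissible generator whose relative entropy satisfies $\eta=c^{-2}N^2+G^2+O(|\delta|^{5/2})$ and
\begin{equation}\label{E:TOP}
\ds\int_0^R\eta\le-\int_0^R\Big(\frac{2N^2}{c^2}+4G^2\Big)+\frac{4\bc^2}{\bR}\,r\av\varrho+C\vartheta.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: The first corner.} Set
\[
p_*=-\frac{2yc}{c^2+y^2}\in(-1,0],\qquad \xi_*=2y+2cp_*,\qquad \lambda=\frac{2c(c^2+y^2)}{\omega(p_*)},
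\]
and
\[
g_*(y,\xi)=\lambda(y)|\xi-\xi_*(y)|+\lambda_0(y)+\lambda_1(y)\xi .
\]
At $\delta=0$ the corner lies strictly inside the support of $\chi$. The relative triple $(\eta_*,\psi_*,\Sigma_*)$ is therefore smooth near $\delta=0$. We choose $\lambda_0,\lambda_1$ so that $g_*$ is tangent. The condition on $\lambda_1$ is
\begin{equation}\label{E:SLOPE}
\int\pa_\xi g_*(y,2y+2cp)\,\omega(p)\dd p=0.
\end{equation}
At $y=0$ we have $\xi_*=\lambda_1=0$, so $g_*$ is admissible. By~\eqref{E:HESS},
\[
\eta_*^{(2)}=(c^2+y^2)\Big(n^2+\frac{q^2}{c^2}\Big)-4ynq=\frac{N^2}{c^2}+G^2 .
\]
Lemma~\ref{L:TAN} then gives $\psi_*^{(2)}=2NG$ and $\Sigma_*^{(2)}=-2c^{-2}N^2-4G^2$.

The flux $\Phi_*$ from~\eqref{E:PHI} is Lipschitz in $R$ and smooth near $(\bR,2\bR)$. By~\eqref{E:BDRY}, its Taylor polynomial of degree two there is $-4\bc^2r\varrho/\bR$. Thus, on the whole bounded range of $(R,b)$,
\begin{equation}\label{E:PHISTAR}
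\Phi_*(R,b)=\Phi_*(\bR,b)-\frac{4\bc^2}{\bR}r\varrho+O\big(|r|(r^2+\varrho^2)\big),\qquad \Phi_*(\bR,b)=O(|\varrho|^3).
\end{equation}

\emph{Step 2: A slow front.} We claim that $\Phi_*(\bR,b)\ge0$ for $0\le b\le2\bR$. By~\eqref{E:PHI} and~\eqref{E:PHISTAR}, it suffices to show that $b\mapsto\Psi(g_*(\bR,\cdot);b)$ is convex on this interval.

Let $\gamma=F/2=\bR/\bc<1$. At $y=\bR$ we have
\[
p_*=-\frac{2\gamma}{1+\gamma^2},\qquad \xi_*=2\bc(\gamma+p_*)<0 .
\]
By~\eqref{E:SLOPE}, $\pa_\xi g_*=2\lambda\big(\int_{-1}^{p_*}\omega-\mathbf 1_{\xi<\xi_*}\big)$. Formula~\eqref{E:PSI} shows that $\Psi$ is a positive multiple of $b^4J(p)$, where $p=\gamma(\xi_*/b-1)$ and
\[
J(p)=\int_{-1}^{p_*}\omega-\int_{-1}^p\varpi=\int_p^{p_*}\omega-\tfrac13p(1-p^2)\omega(p).
\]
For $0<b\le2\bR$ we have $p\le p_*<0$. Since $b\pa_b=-(\gamma+p)\pa_p$,
\begin{align*}
b^{-2}\pa_b^2(b^4J)&=12J+6(\gamma+p)\varpi-(\gamma+p)^2\varpi'\\
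&=12\int_p^{p_*}\omega+4\omega(p)\big[(1-p^2)(p+2\gamma)+p(\gamma+p)^2\big]\\
&=12\int_p^{p_*}\omega-4(1+\gamma^2)(p_*-p)\,\omega(p).
\end{align*}
This is nonnegative, because $\omega$ is nondecreasing on $(-\infty,0]$ and $4(1+\gamma^2)<12$. The claim follows. Together with~\eqref{E:PHISTAR} it gives
\begin{equation}\label{E:SLOW}
\Phi_*(\bR,b)\ge-C\varrho_+^3 .
\end{equation}

\emph{Step 3: A fast front.} Let $W,Z$ be as in the proof of Proposition~\ref{P:BOUND}, with $a=1$. The generator $g_\sharp=y(\xi-W)_+$ is admissible, and its steady values $\bar\eta,\bar\psi,\bar\Sigma$ vanish. We have $|w-W|+|z-Z|\lesssim|\delta|$ and $\chi\lesssim\sqrt{(w-\xi)_+}$. Hence~\eqref{E:TW} gives
\[
\eta_\sharp,\ \Sigma_\sharp=O(|\delta|^{5/2}).
\]
The density $\varpi$ vanishes to order $\frac32$ at $p=1$, and $R$ is bounded below. So~\eqref{E:PSI} gives
\[
\Phi_\sharp(R,b)\gtrsim\big((1+2/F)b-W(R)\big)_+^{5/2}.
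\]
As $W(\bR)=(1+2/F)2\bR$, it follows that $\varrho_+^3\lesssim\Phi_\sharp+|r|^3$.

Now apply~\eqref{E:REL} to $g_*+Kg_\sharp$. For large $K$, the term $K\Phi_\sharp$ absorbs the right-hand side of~\eqref{E:SLOW} up to $O(|r|^3)$, and we obtain~\eqref{E:TOP}.
\end{proof}

\section{Lower order correction}\label{S:LOW}

Define the potentials
\[
m=\int_0^yn,\qquad A=\int_0^yN,\qquad \sigma=\frac{A(s,R)}{\bar m(R)},\qquad \alpha=A-\sigma\bar m,\qquad B=c^2G-2m .
\]
Then $|m|+|\alpha|+|\sigma|\lesssim E^{1/2}$, and $\alpha$ vanishes at $y=0$ and at $y=R$. Conservation of volume gives
\begin{equation}\label{E:MR}
m(s,R)=\bar m(\bR)-\bar m(R)=-\bc^2r+O(r^2).
\end{equation}
By~\eqref{E:NG},
\begin{equation}\label{E:MREC}
(c^{-2}m)_y=c^{-2}N+c^{-4}yB .
\end{equation}

\begin{lemma}\label{L:POT}
The functions $m,\alpha,\sigma$ are Lipschitz, and
\[
m_s=-q,\qquad \dot\sigma=-3\sigma+O(E+D),\qquad \alpha_s=-B-3\alpha+yQ+O(E+D).
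\]
Moreover, for Lipschitz $\beta$ with $\beta(s,0)=0$,
\begin{equation}\label{E:GTEST}
\ds\int_0^RG\beta=\int_0^R\big(G\beta_s+N\beta_y-2G\beta+Q\beta_y\big)-\beta(R)\Big(\frac{\bc^2}{\bR}\av\varrho+O(E+D)\Big).
\end{equation}
\end{lemma}

\begin{proof}
The first identity is~\eqref{E:MASS}. From~\eqref{E:PERT} we find $N_s+3N+B_y=yQ_y$. The weights $c^2$ and $y$ in $N$ are allowed in~\eqref{E:MASS} and~\eqref{E:MOM} up to the wall. We may therefore integrate from $y=0$, and obtain
\begin{align*}
A_s&=-B-3A+yQ-\int_0^yQ,\\
\ds A(s,R)&=-3A(s,R)+2m(s,R)-\int_0^RQ+\av{RP_b-c^4v_b}.
\end{align*}
By~\eqref{E:BDRY}, the last term is $-\bc^2\av{G_b}+O(E+D)=2\bc^2r+O(E+D)$. By~\eqref{E:MR} it cancels $2m(s,R)$ up to $O(E+D)$. Since $|\sigma\dot R|\lesssim E+D$, the equations for $\sigma$ and $\alpha$ follow. All the derivatives just computed are bounded, which gives the Lipschitz property.

For~\eqref{E:GTEST}, subtract~\eqref{E:MASS} with test function $y\beta$ from~\eqref{E:MOM}. The boundary term is $-\beta(R)\av{P_b-Rc^2v_b}$, and $P_b-Rc^2v_b=N_b+O(r^2+\varrho^2)$.
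\end{proof}

Let $\kappa$ be as in Theorem~\ref{T:MAIN}, and put $\kappa'=3-\kappa\ge\kappa$.

\begin{lemma}\label{L:GAP}
We have $k_1>\kappa\kappa'$.
\end{lemma}

\begin{proof}
Let $f>0$ be the first eigenfunction. Multiplying~\eqref{E:SL} by $y$ and integrating gives
\[
(k_1-2)\int_0^{\bR}c^{-4}yf\dd y=-\bR\,\bc^{-2}f'(\bR)>0 .
\]
So $k_1>2$ for all $F<2$. Next substitute $y=\sinh\theta$ and $f=c^{3/2}\phi$. Problem~\eqref{E:SL} becomes the Dirichlet problem
\[
-\phi_{\theta\theta}+\big(\tfrac94-\tfrac{15}4\cosh^{-2}\theta\big)\phi=k\phi,\qquad 0<\theta<L:=\operatorname{artanh}(F/2).
\]
If $F\le\frac95$, then $L\le\frac12\log19<\frac32$. Hence $k_1\ge\frac94+\frac49\pi^2-\frac{15}4>\frac94$.
\end{proof}

We now fix
\[
\beta=\frac{2\kappa'\alpha-4m}{c^2},\qquad \Lambda=\frac{4m^2-4\kappa'\alpha m+\kappa'(\kappa'-\kappa)\alpha^2}{c^4},\qquad
\mathcal L=\int_0^R(\eta+G\beta+\Lambda)\dd y,
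\]
with $\eta$ from Proposition~\ref{P:TOP}. The quadratic part of the integrand is
\[
\ell:=\frac{N^2}{c^2}+G^2+G\beta+\Lambda=\frac{N^2}{c^2}+\frac{(B+\kappa'\alpha)^2-\kappa\kappa'\alpha^2}{c^4},
\]
and $\mathcal L=\int_0^R\ell+O(\vartheta)$.

\begin{proposition}\label{P:LYAP}
We have $\dot{\mathcal L}+2\kappa\mathcal L\le C\vartheta$. For almost all large $s$ we also have $E\le C\mathcal L+C'\vartheta$, with constants $C,C'>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: The differential inequality.} We add~\eqref{E:TOP}, \eqref{E:GTEST} and the derivative of $\int_0^R\Lambda$. By~\eqref{E:MR}, $\beta(R)=4r+O(r^2)$, so the boundary terms in~\eqref{E:TOP} and~\eqref{E:GTEST} cancel up to $O(\vartheta)$. The terms $\Lambda(R)\dot R$ and $\int Q\beta_y$ are $O(\vartheta)$, since $|\beta_y|\lesssim|\delta|+E^{1/2}$. By Lemma~\ref{L:POT}, replacing $\alpha_s$ by $-(B+3\alpha)$ also costs $O(\vartheta)$. After this replacement, \eqref{E:NG} and $\alpha_y=N-\sigma c^2$ give
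\begin{align*}
G\beta_s&=4G^2+\frac{4yGN}{c^2}-\frac{2\kappa'G(B+3\alpha)}{c^2},\\
N\beta_y-2G\beta&=(2\kappa'-4)\frac{N^2}{c^2}-\frac{4yGN}{c^2}-2\kappa'\sigma N-\frac{2q\beta}{c^2},\\
\Lambda_s&=\frac{2q\beta}{c^2}+\frac{2\kappa'\big(2m-(\kappa'-\kappa)\alpha\big)(B+3\alpha)}{c^4}.
\end{align*}
The sum of these three expressions and $-2c^{-2}N^2-4G^2$ is
\begin{multline*}
-2\kappa\frac{N^2}{c^2}-2\kappa'\sigma N-\frac{2\kappa'(B+3\alpha)\big(B+(\kappa'-\kappa)\alpha\big)}{c^4}\\
=-2\kappa\ell-2\kappa'\sigma N-2(\kappa'-\kappa)\frac{(B+\kappa'\alpha)^2}{c^4}.
\end{multline*}
Since $\int_0^R\sigma N=\sigma^2\bar m(R)\ge0$, the first claim follows.

\emph{Step 2: Coercivity.} As $\alpha$ vanishes at both ends,
\[
\int_0^Rc^{-2}N^2=\int_0^Rc^{-2}\alpha_y^2+\sigma^2\bar m(R).
\]
By Proposition~\ref{P:CONV}, $R\to\bR$. By Lemma~\ref{L:GAP}, the first eigenvalue of~\eqref{E:SL} on $(0,R)$ then exceeds $\kappa\kappa'$ by a fixed amount for large $s$. Hence $\int\ell\gtrsim\int(N^2+B^2)$. The right-hand side controls $m$ uniformly by~\eqref{E:MREC}. It therefore controls $r$ by~\eqref{E:MR}, and $G$ and $\delta$ in $L^2$ by~\eqref{E:NG}. Thus $\int\ell\gtrsim E$.
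\end{proof}

\section{Proof of the Main Theorem}\label{S:PROOF}

Part (a) is proved in Appendix~\ref{A:EX}.

\begin{proof}[Proof of part (b)]
The functional $\mathcal L$ is bounded. By Proposition~\ref{P:LYAP}, for almost all large $s$,
\[
e^{2\kappa s}E(s)\lesssim1+\int_1^se^{2\kappa s'}\vartheta(s')\dd s'+e^{2\kappa s}\vartheta(s).
\]
We integrate over $(j-1,j)$, and use~\eqref{E:THETA} and the monotonicity of $E$. The numbers $x_j=e^{2\kappa j}E(j)$ then satisfy
\[
x_j\le C+C\sum_{i<j}E(i)^{1/8}x_i,\qquad\text{and so}\qquad x_j\le C\prod_{i<j}\big(1+CE(i)^{1/8}\big).
\]
Since $E(i)\to0$, the product is $e^{o(j)}$, and $E$ decays exponentially. But then the product converges, and
\begin{equation}\label{E:RATE}
E(s)\lesssim e^{-2\kappa s}.
\end{equation}
In the original variables this is (b), with~\eqref{E:SS} evaluated at time $t+\frac13$. Removing this shift causes a relative error $O(t^{-1})$.
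\end{proof}

\begin{proof}[Proof of part (c)]
Here $\kappa=\frac32$. By~\eqref{E:ENERGY} and~\eqref{E:RATE}, the function $e^{3s/2}(E+D)$ is integrable. In particular, Lemma~\ref{L:POT} gives $\sigma=o(e^{-3s/2})$.

Let $f_j$ be the eigenfunctions of~\eqref{E:SL}, continued beyond $\bR$ as solutions of the differential equation. Set
\[
\mathsf a_j=\int_0^Rc^{-4}\alpha f_j,\qquad \mathsf b_j=\int_0^Rc^{-4}Bf_j .
\]
Lemma~\ref{L:POT} gives $\dot{\mathsf a}_j=-3\mathsf a_j-\mathsf b_j+O_j(E+D)$. Next we use~\eqref{E:GTEST} with test function $c^{-2}f_j$, which is $O(r)$ at $y=R$. Together with $m_s=-q$ and~\eqref{E:NG}, this gives
\[
\dot{\mathsf b}_j=\int_0^Rc^{-2}Nf_j'+O_j(E+D)=k_j\mathsf a_j+O_j(E+D).
\]
The eigenvalues of this system are $-\frac32\pm i\sqrt{k_j-9/4}$. By variation of constants, $e^{3s/2}\mathsf a_j$ and $e^{3s/2}\mathsf b_j$ differ by $o(1)$ from sinusoids of frequency $\sqrt{k_j-9/4}$.

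By~\eqref{E:MR}, \eqref{E:MREC} and an integration by parts,
\[
r=-\int_0^Rc^{-4}(2\alpha+B)\,y\dd y+O(|\sigma|+E).
\]
Given $\varepsilon>0$, approximate the function $y$ within $\varepsilon$ in $L^2(0,\bR)$ by a finite combination of the $f_j$. We have $\|2\alpha+B\|_{L^2}\lesssim e^{-3s/2}$ and $R\to\bR$. We thus obtain a trigonometric polynomial $\mathfrak p_\varepsilon$ with
\[
\limsup_{s\to\infty}|e^{3s/2}r(s)-\mathfrak p_\varepsilon(s)|\le C\varepsilon .
\]
The supremum of the modulus of a trigonometric polynomial equals its upper limit at infinity. Hence the $\mathfrak p_\varepsilon$ converge uniformly on $\R$ as $\varepsilon\to0$. Finally, $X=e^{2s}(\bR+r)$ and $s=\frac13\log(3t)+o(1)$, which gives (c).
\end{proof}

\begin{proof}[Proof of part (d)]
We use the classical hodograph transformation. Let $(s,y)$ now be parameters with $0\le y\le\bR$, let $\mathsf m(s,y)$ denote the volume coordinate, and put
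\[
u=2e^{-s}y,\qquad h=e^{-2s}c^2,\qquad t=\tfrac13e^{3s}T(s,y).
\]
System~\eqref{E:SW} says that the forms $\mathrm dx=u\dd t+h^{-1}\mathrm d\mathsf m$ and $u\dd\mathsf m-\frac12h^2\mathrm dt$ are closed. Differentiation shows that both are closed if
\[
\mathsf m_y=c^2\big(T+\tfrac13T_s\big),\qquad \mathsf m_s=\tfrac13c^4T_y .
\]
With $\mu=-\frac32+i\sqrt{k_1-9/4}$, a solution is
\[
\mathsf m=\bar m+\operatorname{Re}(e^{\mu s})f_1,\qquad T=1+\operatorname{Re}\Big(\frac{3e^{\mu s}}{\mu+3}\Big)\frac{f_1'}{c^2}.
\]
For large $s$ the map $(s,y)\mapsto(\frac13\log 3t,\mathsf m)$ is $C^1$-close to $(s,\bar m(y))$. It sends the sides $y=0$ and $y=\bR$ to $\mathsf m=0$ and $\mathsf m=\bar m(\bR)$. It can therefore be inverted for $t\ge t_0$, and we obtain a smooth solution of~\eqref{E:SW}--\eqref{E:BC}.

On the front, $\dot X=2\bR(3t)^{-1/3}T^{1/3}$. Since $f_1'(\bR)\ne0$, there is $d\in\mathbb C\setminus\{0\}$ such that
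\[
\dot X=2\bR(3t)^{-1/3}\big(1+\operatorname{Re}(d\,t^{\mu/3})+O(t^{-1})\big).
\]
We integrate and move the origin of time to $t_0$. The resulting $\mathfrak p$ is a nonzero sinusoid.
\end{proof}

\appendix
\section{Existence of entropy solutions}\label{A:EX}

We use a semi-discrete Lax--Friedrichs scheme on a dilating mesh, written as a convex combination of Riemann averages as in~\cite{HLL}. In this appendix $U=(h,hu)$, and $\mathbf f(U)$ is the flux in~\eqref{E:SW}. Choose $K>\operatorname{ess\,sup}(|u_0|+2\sqrt{h_0})$, and define the compact convex set
\[
\mathcal R=\{U:\ h\ge0,\ |hu|\le Kh-2h^{3/2}\}.
\]
We need three known facts.
\begin{enumerate}
\item[(i)] The Riemann problem with data in $\mathcal R$ has a self-similar solution, possibly containing vacuum, with values in $\mathcal R$ and wave speeds in $[-K,K]$. It satisfies the entropy inequality for each convex $g$. See~\cite{Da}.
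\item[(ii)] Suppose that a sequence is bounded in $W^{-1,\infty}$, and is the sum of a sequence compact in $H^{-1}_{\rm loc}$ and one bounded in $L^1_{\rm loc}$. Then it is compact in $H^{-1}_{\rm loc}$~\cite{Mu}.
\item[(iii)] Suppose that $U^J$ takes values in $\mathcal R$, and that $\pa_t\eta_g(U^J)+\pa_x\psi_g(U^J)$ is compact in $H^{-1}_{\rm loc}$ for every $g\in C^2$. Then a subsequence converges almost everywhere~\cite{LPS}.
\end{enumerate}

\emph{Step 1: The front state.} The states reached from a left state $(h,u)$, $h>0$, by a wave of the first family are $(\tilde h,u-\phi(\tilde h;h))$, where
\[
\phi=2\big(\sqrt{\tilde h}-\sqrt h\big)\quad(\tilde h\le h),\qquad
\phi=(\tilde h-h)\sqrt{\frac{\tilde h+h}{2\tilde hh}}\ \ge\ 2\big(\sqrt{\tilde h}-\sqrt h\big)\quad(\tilde h\ge h).
\]
The function $b\mapsto b+\phi(b^2/F^2;h)$ starts at $-2\sqrt h$ and has slope at least one. If $u+2\sqrt h>0$, let $b(U)$ be the point where it equals $u$. Then $(1+2/F)b\le u+2\sqrt h$. Otherwise let $b(U)=0$, in which case the wave is a rarefaction ending in vacuum.

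In both cases $U\in\mathcal R$ implies $U_b\in\mathcal R$, and the wave from $U$ to $U_b$ has speeds in $[-K,b]$. The function $b(U)$ is locally Lipschitz on $\{h>0\}$.

\emph{Step 2: The scheme.} Divide $(0,X)$ into $J$ cells of length $\Delta=X/J$, carrying states $U_1,\dots,U_J$. Put
\[
b=b(U_J),\qquad U_0=(h_1,-h_1u_1),\qquad \varsigma_j=jb/J,\qquad \mathbf f_j(U)=\mathbf f(U)-\varsigma_jU .
\]
We solve the ordinary differential equations
\[
\dot X=b,\qquad \frac{\mathrm d}{\mathrm dt}(\Delta U_j)=\mathcal F_{j-1}-\mathcal F_j,
\]
where $\mathcal F_J=\mathbf f_J(U_b)$ and, for $0\le j<J$,
\[
\mathcal F_j=\tfrac12\big(\mathbf f_j(U_j)+\mathbf f_j(U_{j+1})\big)-(K+1)(U_{j+1}-U_j).
\]
The initial values are $X_0$ and the cell averages of $(h_0+1/J)(1,u_0)$. These averages lie in $\mathcal R$ for large $J$.

For $j<J$, let $\bar U_j\in\mathcal R$ be the average of the Riemann solution with data $U_j,U_{j+1}$ over the speeds $(\varsigma_j-2K,\varsigma_j+2K)$. Let $\bar U_J\in\mathcal R$ be the average over $(b-2K,b)$ of the wave from Step~1. Integrating the conservation law across these fans, we find
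\begin{equation}\label{E:CONVEX}
\Delta\dot U_j=2K(\bar U_{j-1}-U_j)+2K(\bar U_j-U_j)+(U_{j-1}-U_j)+\mathbf 1_{j<J}(U_{j+1}-U_j).
\end{equation}
Each term points from $U_j$ to a point of the convex set $\mathcal R$, so $\mathcal R$ is invariant. Also $\Delta\dot h_j\ge-(4K+2)h_j$, so $h_j$ stays positive. Since $0\le\dot X\le K$, the scheme has a global solution.

\emph{Step 3: Entropy inequalities.} For $j<J$, define $\mathcal Q_j^g$ by the formula for $\mathcal F_j$ with $(U,\mathbf f)$ replaced by $(\eta_g,\psi_g)$. Let $\mathcal Q_J^g=\Psi(g;b)$. Note that $\mathcal Q_0^g=0$ for even $g$. Define $d_j^g$, which is linear in $g$, by
\begin{equation}\label{E:CELL}
\frac{\mathrm d}{\mathrm dt}\big(\Delta\,\eta_g(U_j)\big)+\mathcal Q_j^g-\mathcal Q_{j-1}^g=-d_j^g .
\end{equation}
For convex $g$, multiply~\eqref{E:CONVEX} by $\nabla\eta_g(U_j)$. Use $\nabla\eta_g(U_j)(\bar U-U_j)\le\eta_g(\bar U)-\eta_g(U_j)$, and bound $\eta_g(\bar U)$ by Jensen's inequality and the entropy inequality across the fan. This gives
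\[
d_j^g\ge\mathbf 1_{j<J}\big[\eta_g(U_{j+1})-\eta_g(U_j)-\nabla\eta_g(U_j)(U_{j+1}-U_j)\big]\ge0 .
\]
For $g=\xi^2/2$ we have $\mathcal Q_0^g=0\le\mathcal Q_J^g$, and $\eta_g$ is uniformly convex on $\mathcal R$ by~\eqref{E:HESS}. For any $g\in C^2$, the functions $C_g\xi^2\pm g$ are convex on $[-K,K]$ if $C_g$ is large. Summing~\eqref{E:CELL} over $j$ therefore yields, uniformly in $J$,
\begin{equation}\label{E:DISS}
\int_0^\infty\sum_{1\le j<J}|U_{j+1}-U_j|^2\dd t\le C,\qquad \int_0^\infty\sum_j|d_j^g|\dd t\le C_g' .
\end{equation}

\emph{Step 4: The limit.} Let $U^J$ be the piecewise constant approximation, and let $\varsigma=x\dot X/X$ be the mesh velocity. Let $\psi_g^J$ be the sum of $\varsigma\eta_g(U^J)$ and the piecewise linear interpolant of the $\mathcal Q_j^g$. Then~\eqref{E:CELL} says that the distribution $\pa_t\eta_g(U^J)+\pa_x\psi_g^J$ is the function equal to $-d_j^g/\Delta$ on the $j$th cell.

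The functions $\eta_g,\psi_g$ are Lipschitz on $\mathcal R$. Hence $\psi_g^J-\psi_g(U^J)$ is bounded, and on the cells $1<j<J$ it is
\[
O\big(|U_{j+1}-U_j|+|U_j-U_{j-1}|+J^{-1}\big).
\]
By~\eqref{E:DISS} it tends to zero in $L^2$ on bounded time intervals.

Along a subsequence, the fronts converge locally uniformly to some $X$, and the speeds $b(U_J)$ generate a Young measure $\nu_t$ on $[0,K]$ with $\dot X=\av b$. By~\eqref{E:DISS}, (ii) and (iii), we may also assume that $U^J$ converges almost everywhere in $\{0<x<X(t)\}$.

If $\varphi$ is smooth and admissible, linearity in $g$ and the inequality $d_j^{\varphi(t,x,\cdot)}\ge0$ give
\[
\pa_t\eta_\varphi(U^J)+\pa_x\psi_\varphi^J\le\eta_{\varphi_t}(U^J)+\psi^J_{\varphi_x}.
\]
Integrate this over the moving domain. The flux through the wall is zero, and the flux through the front is $\Psi(\varphi;b(U_J))$. Letting $J\to\infty$ gives~\eqref{E:DEF}.

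A general admissible $\varphi$ is extended evenly in $t$ and by $\varphi(t,-x,\xi)=\varphi(t,x,-\xi)$. We then mollify it with a kernel which is even in each variable. This preserves admissibility, and~\eqref{E:DEF} passes to the limit by dominated convergence. Theorem~\ref{T:MAIN}(a) is proved.\qed

\end{document}
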